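\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\1}{\mathds{1}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The maximal size of a Fr\"ohlich multipolaron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Fr\"ohlich polarons with coupling constant $\alpha$ and Coulomb
repulsion $U$. We prove that for every $U>2\alpha$ the number of polarons in a
bound cluster is bounded. We also prove that below a critical value of $\alpha$
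there is no bipolaron for any $U\ge2\alpha$, and that for a fixed ratio
$U/\alpha>2$ and small $\alpha$ no cluster binds at all.
\end{abstract}

\maketitle

\section{Introduction}
Let $\F$ be the bosonic Fock space over $L^2(\R^3)$, with annihilation
operators $a(y)$ and number operator $\N$. For real $h$ we put
$\phi(h)=a(h)+a^*(h)$. The Fr\"ohlich Hamiltonian for $N$ polarons is
\[
H_N=T+\N-\sum_{i=1}^N\phi(G_i)+UW,\qquad
T=\sum_{i=1}^Np_i^2,\quad W=\sum_{i<j}\frac1{|x_i-x_j|}.
\]
Here $p_i=-i\nabla_{x_i}$, $G_i(y)=G(y-x_i)$, and
\[
G(y)=\frac{\sqrt\alpha}{\pi^{3/2}|y|^2},\qquad\text{so that}\quad
(G\star G)(x)=\frac{\alpha}{|x|}.
\]
This is the Hamiltonian of~\cite{FLST}, written in position space. It is a
quadratic form on the space $\mathcal Q$ of wave functions on which $T+\N$ is
finite. For $\alpha>0$ and $U\ge 2\alpha$ we define
\[
E_N=\inf\{\langle\Psi,H_N\Psi\rangle\colon\Psi\in\mathcal Q,\ \|\Psi\|=1\},
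\qquad E_0=0.
\]
We treat two cases together: \emph{electrons} (antisymmetric wave functions, two
spin states), and particles without any symmetry restriction, for which $E_N$ is
the bosonic energy. Moving two groups of particles apart gives
$E_N\le E_k+E_{N-k}$ (see~\cite{GM}). We say that $N\ge2$ polarons \emph{bind}
if
\[
E_N<E_k+E_{N-k}\qquad\text{for all }k=1,\dots,N-1.
\]
At large distances the lattice screens the repulsion $U/r$ down to
$(U-2\alpha)/r$. The number
\[
\epsilon\coloneqq1-\frac{2\alpha}{U}
\]
is the ratio of the high-frequency to the static dielectric constant, so real
crystals have $U>2\alpha$.

We ask how many polarons can bind. This is the analogue of the ionization
problem for atoms and molecules, treated for instance in
\cite{Lieb1984,FNV,Goto,OpenAI}, but here no nucleus is present and the binding
force comes from a quantized field. Frank, Lieb, Seiringer and
Thomas~\cite{FLST} proved that $E_N/N$ is bounded below if $U>2\alpha$, and that
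nothing binds if $U$ exceeds some $U_c(\alpha)$. For $N=2$ they excluded binding
when $U/\alpha$ exceeds an explicit constant; this constant was lowered
in~\cite{BB}, but it remained far above $2$. On the other hand, at strong
coupling any prescribed number of polarons can bind if $U/\alpha$ is slightly
larger than $2$; see~\cite{MS,Lewin,AL}.

As far as we know, two questions about the range $2\alpha<U<U_c(\alpha)$ have
remained open. The first is whether arbitrarily large clusters, that is, a
self-bound polaron liquid or solid, can occur. The second is whether binding
requires a minimal coupling strength, as variational computations for the
bipolaron predict~\cite{VPD}. The following theorems answer them.

\begin{theorem}[Maximal size]\label{thm.size}
There is a universal constant $C$ such that, for all $\alpha>0$ and $U>2\alpha$,
if $N$ polarons bind, then
\[
N\le C(1+\alpha)^{2/3}\epsilon^{-3}.
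\]
For electrons we also have
$N\le C\big(\alpha^{-1/2}\epsilon^{-3/2}+(1+\alpha)^{2/3}\epsilon^{-5/3}\big)$.
\end{theorem}

\begin{theorem}[No binding at weak coupling]\label{thm.weak}
There is a universal constant $c>0$ such that, for $U\ge2\alpha$, the equality
$E_N=NE_1$ holds in each of the following cases:
\begin{enumerate}
\item[(i)] $\alpha N\le c$;
\item[(ii)] $\alpha\le c\,\epsilon^3$, with $N$ arbitrary.
\end{enumerate}
\end{theorem}

By (i), for $\alpha\le c/2$ there is no bipolaron in the whole physical range of
$U$. By (ii), one can take $U_c(\alpha)=2\alpha+C\alpha^{4/3}$ for small
$\alpha$. Theorem~\ref{thm.size} also determines the energy of large systems.

\begin{corollary}\label{cor}
Let $U>2\alpha$, and let $N_c$ be the largest number of polarons that bind
($N_c=1$ if none do). There is $n_*\le N_c$ such that
\[
E_{N+n_*}=E_N+E_{n_*}\qquad\text{for all }N\ge N_c^2 .
\]
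In particular, $\lim_{N\to\infty}E_N/N=E_{n_*}/n_*$ is attained by a finite
cluster.
\end{corollary}

\begin{remark}
The threshold $2\alpha$ in Theorem~\ref{thm.size} is sharp. If only finitely
many $N$ bind, then $E_N/N$ is bounded below. This fails for
$U<2\alpha$~\cite{GM}, and for bosons it also fails at $U=2\alpha$~\cite{BFL}.
The latter fact shows that, for bosons, Theorem~\ref{thm.weak} (i) needs a
restriction on $N$. We do not decide whether electrons can bind when $\alpha$ is
small and neither (i) nor (ii) holds, and we do not claim that our exponents are
optimal.
\end{remark}

Our starting point is the exterior estimate in Goto's work on reduced
Hartree--Fock molecules~\cite[Section 2]{Goto}. There one cuts the state along a
plane, applies the binding inequality, and averages over the planes, so that the
square of the particle number is compared with a screened potential. This moving
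plane method is due to Nam, Van Den Bosch, Frank and
Killip~\cite{NV,FKN,FNV}. Our proofs have three ingredients:
\begin{enumerate}
\item A bound on the electron--phonon energy that is linear in $N$.
\item A binding inequality for a plane cut in which only the screened repulsion
$(U-2\alpha)/r$ appears.
\item A Hardy inequality for one polaron, relative to its exact ground state
energy.
\end{enumerate}

For the first ingredient: We complete the square in the field, keep only
disjoint balls around the particles as in Onsager's lemma, and use the
commutator idea of Lieb and Yamazaki~\cite{LYam} in each ball. This gives an
explicit form of the stability theorem of~\cite{FLST}. For electrons it also
gives stability at $U=2\alpha$, which that theorem does not cover.

For the second ingredient: The new difficulty is the quantized field. Each
fragment needs a Fock space of its own, and if we simply cut the field along the
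plane, the screening is lost. We remove from each fragment the polarization
caused by the other one, and continue its own polarization across the plane by a
coherent state. The first operation costs no kinetic energy, and the cost of the
second is integrable over the planes.

For the third ingredient: To prove that $E_N$ equals $NE_1$, we cannot afford
any error in the self-energy of an isolated polaron. We give each particle the
phonons in a ball that moves with it, using Fock space localization in the style
of~\cite{DG}. All errors then decay like the inverse square of the distance to
the nearest neighbor. As in Lieb's method~\cite{Lieb1984}, which is the other
tool in~\cite[Section 2]{Goto}, such errors are absorbed by a Hardy inequality.

\section*{Outline}
Section 2 contains the bound on the electron--phonon energy. In Section 3 we cut
the system by planes and bound the size of a cluster from above. Section 4 is
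devoted to a single polaron. In Section 5 we show that a bound cluster contains
more than $c/\alpha$ particles. The theorems follow by comparing the two bounds.

\section*{Conventions}
The letters $C$ and $c$ denote positive universal constants. We write
$X=(x_1,\dots,x_N)$ and $\delta_i=\min_{j\ne i}|x_i-x_j|$, with
$\delta_1=\infty$ if $N=1$. A subscript $i$ on the functions $G,F,g,f,J$ means
translation to $x_i$. The inner product and norm of $L^2(\R^3)$ are
$\langle\cdot,\cdot\rangle_2$ and $\|\cdot\|_2$.

A wave function is a map $X\mapsto\Psi(X)$ with values in the product of the
spin space and $\F$. The inner product and norm of that space are
$(\cdot,\cdot)$ and $|\cdot|$, and $\langle A\rangle_\Psi$ is the quadratic form
of $A$ at $\Psi$. With $d\Gamma(w)=\int w(y)a^*(y)a(y)\,dy$, $w\ge0$, we have
\begin{equation}\label{cs}
|a(h)\Psi|^2\le\Big(\int\frac{h^2}{w}\Big)(\Psi,d\Gamma(w)\Psi),\qquad
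|a^*(h)\Psi|^2=|a(h)\Psi|^2+\|h\|_2^2|\Psi|^2 .
\end{equation}
For real $h$, possibly depending on $X$, the Weyl operator
$D(h)=e^{a^*(h)-a(h)}$ satisfies
\begin{equation}\label{weyl}
\begin{split}
D(h)^*a(y)D(h)&=a(y)+h(y),\\
D(h)^*p_jD(h)&=p_j-i\big(a^*(\nabla_{x_j}h)-a(\nabla_{x_j}h)\big).
\end{split}
\end{equation}

\section{Electron--phonon energy estimate}
Let $\Psi^{\rm abs}$ be the pointwise modulus of $\Psi$ in the position
representation of both particles and phonons, with the Euclidean norm in the
spin indices. Passing to $\Psi^{\rm abs}$ does not increase $T$ and does not
change $\N$ or any function of $X$. We define
\[
I[\Psi]\coloneqq2\sum_{i=1}^N\iint G_i(y)
\big(\Psi^{\rm abs}(X),a(y)\Psi^{\rm abs}(X)\big)\,dy\,dX .
\]
For real functions $h_i(X,y)$ it follows that
\begin{equation}\label{dom}
\Big|\sum_i\langle\phi(h_i)\rangle_\Psi\Big|\le I[\Psi]
\qquad\text{if } |h_i|\le G_i .
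\end{equation}
The next lemma shows in particular that the coupling term of $H_N$ is an
absolutely convergent integral on $\mathcal Q$.

\begin{lemma}\label{lem.coupling}
For every normalized $\Psi$ with $\langle T+\N\rangle_\Psi<\infty$,
\[
I[\Psi]\le\Big\langle\frac12T+\N+2\alpha W+C\alpha\sum_i\delta_i^{-1}
\Big\rangle_\Psi+C(\alpha+\alpha^2)N .
\]
\end{lemma}

\begin{proof}
We may assume $\Psi=\Psi^{\rm abs}$. Put $G^\eta=G\,\1(|y|>\eta)\in L^2$. By
monotone convergence it is enough to bound
$\sum_i\langle\phi(G_i^\eta)\rangle_\Psi$ uniformly in $\eta>0$.

\textbf{Step 1} (completing the square).
Let $r_0\in(0,1]$ and $r_i=\min\{r_0,\delta_i/2\}$. The balls
$B_i=\{|y-x_i|<r_i\}$ are disjoint. We set
\[
c_i(y)=a(y)-\sum_{j\ne i}G_j^\eta(y),\quad
\N_i=\int_{B_i}c_i^*c_i,\quad
\phi_i(h)=\int h\,(c_i+c_i^*).
\]
Note that $c_i(y)$ does not depend on $x_i$. Since
$\langle G_i^\eta,G_j^\eta\rangle_2\le\alpha|x_i-x_j|^{-1}$, we get
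\begin{align}
\N-\sum_i\phi(G_i^\eta)+2\alpha W
&\ge\int\Big(a-\sum_jG_j^\eta\Big)^*\Big(a-\sum_jG_j^\eta\Big)
-\sum_i\|G_i^\eta\|_2^2\notag\\
&\ge\sum_i\Big(\N_i-\phi_i(\1_{B_i}G_i^\eta)-\frac{C\alpha}{r_i}\Big).
\label{square}
\end{align}
In the second line we dropped the integral outside the balls and used
$\int_{B_i^c}G_i^2\le C\alpha/r_i$.

\textbf{Step 2} (one ball).
With $u=|x_i-y|$, let
\[
K_i(y)=G_i(y)\,\frac{x_i-y}{u}\,\min\{(u-\eta)_+,(r_i-u)_+\},\qquad
L_i=\1_{B_i}G_i^\eta-\dv_{x_i}K_i .
\]
The field $G_i(y)(x_i-y)/u$ has zero divergence for $u\neq0$, and
$|\nabla_{x_i}r_i|\le1$. Hence $L_i$ vanishes unless $r_i/2\le u\le r_i$, and
$|L_i|\le3G_i$. Thus $K_i$ and $L_i$ are supported in $\overline{B_i}$, with
$\|K_i\|_2^2\le C\alpha r_0$ and $\|L_i\|_2^2\le C\alpha/r_i$. We integrate by
parts in $x_i$ and use \eqref{cs} for $c_i$:
\[
\langle\phi_i(\dv_{x_i}K_i)\rangle_\Psi
=-2\,\mathrm{Re}\langle\nabla_i\Psi,\phi_i(K_i)\Psi\rangle
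\le\frac12\|p_i\Psi\|^2+C\alpha r_0\langle\N_i+1\rangle_\Psi .
\]
Also $\phi_i(L_i)\le\frac12\N_i+C\alpha/r_i$. We choose
$r_0=\min\{1,c/\alpha\}$ so that $C\alpha r_0\le1/2$, and insert these bounds in
\eqref{square}. Since $r_i^{-1}\le r_0^{-1}+2\delta_i^{-1}$, the lemma follows.
\end{proof}

From now on we put $\gamma=1$ for electrons and $\gamma=\epsilon^{-4/3}$
otherwise.

\begin{lemma}\label{lem.apriori}
Let $U>2\alpha$, or let $U=2\alpha$ in the case of electrons. Then
\begin{equation}\label{stab}
H_N\ge\frac{U-2\alpha}{2}\,W-C(\alpha+\gamma\alpha^2)N .
\end{equation}
If $U>2\alpha$, $\|\Psi\|=1$ and $\langle H_N\rangle_\Psi\le\alpha N$, then
\begin{equation}\label{apriori}
I[\Psi]\le C\Lambda N,\qquad
\Lambda\coloneqq\epsilon^{-1}(\alpha+\gamma\alpha^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dom} and Lemma~\ref{lem.coupling},
\[
H_N\ge\frac12T+(U-2\alpha)W-A\sum_i\delta_i^{-1}-C(\alpha+\alpha^2)N,
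\qquad A=C\alpha .
\]
For electrons, the inequality of Lieb and Yau~\cite[Theorem 5]{LYau} states that
$T\ge c\sum_i\delta_i^{-2}$, and \eqref{stab} follows. Without symmetry we claim
that, for $0<\tau\le1$,
\begin{equation}\label{nn}
A\sum_i\delta_i^{-1}\le\frac12T+\tau AW+CA^2\tau^{-4/3}N .
\end{equation}
Since $U-2\alpha\ge2\alpha\epsilon$, the choice $\tau=c\epsilon$ then gives
\eqref{stab}.

To prove \eqref{nn}, fix all $x_j$ with $j\neq i$ and consider
\[
V(x_i)=A\Big(\delta_i^{-1}-\frac\tau2\sum_{j\ne i}|x_i-x_j|^{-1}\Big)_+ .
\]
Let $Q$ be a cube of side $r$, and let $n$ be the number of $x_j$ within
distance $r$ of $Q$. If $x_i\in Q$, $\delta_i<r$ and $V(x_i)>0$, then $n\ge1$
and $\delta_i<6r/(\tau n)$. Therefore
\[
\int_{Q\cap\{\delta_i<r\}}V^{3/2}
\le CnA^{3/2}\min\Big\{r,\frac r{\tau n}\Big\}^{3/2}
\le\frac{C(Ar)^{3/2}}{\tau}.
\]
Where $\delta_i\ge r$ we have $V\le A/r$. We take $r=c\tau^{2/3}/A$, tile $\R^3$
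by such cubes, and apply the Sobolev inequality in each of them. This gives
$V\le\frac12p_i^2+Cr^{-2}$, and summing over $i$ proves \eqref{nn}.

Now let $\langle H_N\rangle_\Psi\le\alpha N$. Then \eqref{stab} gives
$\alpha\langle W\rangle_\Psi\le C\Lambda N$, and \eqref{dom} gives
$\langle T+\N\rangle_\Psi\le I[\Psi]+\alpha N$. We apply
Lemma~\ref{lem.coupling} with $4\alpha$ in place of $\alpha$, which doubles $I$.
As $\sum_i\delta_i^{-1}\le2W$, we obtain
\[
2I[\Psi]\le\langle T+\N+C\alpha W\rangle_\Psi+C(\alpha+\alpha^2)N
\le I[\Psi]+C\Lambda N .\qedhere
\]
\end{proof}

\section{Splitting by a plane}
Fix $s>0$. We decompose $G=F+g$, where
\[
F(y)=\frac{\sqrt\alpha}{\pi^{3/2}\max\{|y|,s\}^2}.
\]
Then $F\in H^1(\R^3)$, $0\le F,g\le G$, and
\begin{equation}\label{Fprop}
g(y)=0\ \text{ for }|y|\ge s,\qquad
|\nabla F(y)|\le C\sqrt\alpha\,|y|^{-3}\1(|y|>s).
\end{equation}
For $\nu\in\mathbb S^2$ and $t\in\R$, let $\1_\pm$ be the indicator functions of
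the half-spaces $\Omega_\pm=\{\pm(\nu\cdot y-t)>0\}$. Let
$\chi(\tau)=\sin\frac\pi4(1+\tau)$ for $|\tau|\le1$, extended by constants, and
put
\[
\chi_\pm(x)=\chi\big(\pm(\nu\cdot x-t)/s\big),\qquad\chi_+^2+\chi_-^2=1 .
\]
For $\omega\in\{+,-\}^N$ we write $S_\pm=\{i\colon\omega_i=\pm\}$ and
\[
\chi_\omega(X)=\prod_i\chi_{\omega_i}(x_i),\qquad
\Psi_\omega=\chi_\omega\Psi,\qquad
W_\omega=\sum_{i\in S_+,\,j\in S_-}\frac1{|x_i-x_j|}.
\]

\begin{lemma}[Screened binding inequality]\label{lem.cut}
For every $\Psi\in\mathcal Q$ and every $\omega$,
\begin{align*}
(E_{|S_+|}+E_{|S_-|})\|\Psi_\omega\|^2
&\le\big\langle H_N-(U-2\alpha)W_\omega\big\rangle_{\Psi_\omega}\\
&\quad+\sum_i\Big\langle\phi(\1_{-\omega_i}g_i)
+\|\1_{-\omega_i}\nabla F_i\|_2^2\Big\rangle_{\Psi_\omega}.
\end{align*}
\end{lemma}

\begin{proof}
We write $G_\pm=\sum_{i\in S_\pm}G_i$, and define $F_\pm$ and $g_\pm$ in the
same way.

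\textbf{The trial state.}
We factorize $\F=\F(\Omega_+)\otimes\F(\Omega_-)$ and add a new copy
$\F'(\Omega_-)$ in its vacuum $|0\rangle$. The field of the fragment $S_+$ is
$\F(\Omega_+)\otimes\F'(\Omega_-)\cong\F$. With the Weyl operator of this field,
we define
\[
\Phi_+=D(h_+)\big(\Psi_\omega\otimes|0\rangle\big),\qquad
h_+=-\1_+F_-+\1_-F_+ .
\]
The particles in $S_-$ and the old factor $\F(\Omega_-)$ are spectators. The
function $\Phi_+$ has the required symmetry in the particles of $S_+$. Hence
$\langle H_{|S_+|}\rangle_{\Phi_+}\ge E_{|S_+|}\|\Psi_\omega\|^2$. This includes
the case $S_+=\emptyset$, where $H_0=\N$. We define $\Phi_-$ by exchanging the
two signs.

\textbf{Kinetic energy.}
Let $i\in S_+$. The function $F_-$ does not depend on $x_i$. So by \eqref{weyl}
the correction to $p_i$ acts only on the new vacuum, where it creates one
phonon. The cross term vanishes, and
\[
\|p_i\Phi_+\|^2=\|p_i\Psi_\omega\|^2
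+\big\langle\|\1_-\nabla F_i\|_2^2\big\rangle_{\Psi_\omega}.
\]

\textbf{Field energy.}
By \eqref{weyl}, the expectation of $\N-\phi(G_+)$ in $\Phi_+$ equals the
expectation in $\Psi_\omega$ of
\begin{align*}
&d\Gamma(\1_+)-\phi\big(\1_+(G_++F_-)\big)+\|\1_+F_-\|_2^2+\|\1_-F_+\|_2^2\\
&\qquad+2\langle G_+,\1_+F_-\rangle_2-2\langle G_+,\1_-F_+\rangle_2 .
\end{align*}
We add the corresponding expression for $\Phi_-$. The sum is
\begin{align*}
&\N-\phi(G_++G_-)+\phi(\1_+g_-+\1_-g_+)\\
&\qquad+2\langle G_+-g_-,\1_+F_-\rangle_2+2\langle G_--g_+,\1_-F_+\rangle_2 .
\end{align*}
Since $g\ge0$ and $0\le F\le G$, the second line is at most
$2\langle G_+,G_-\rangle_2=2\alpha W_\omega$. The repulsion inside the two
fragments is $U(W-W_\omega)$. Adding all terms proves the lemma.
\end{proof}

We now move the plane.

\begin{lemma}\label{lem.upper}
If $U>2\alpha$ and $N$ polarons bind, then
\[
\alpha\epsilon N\le C\big(\Lambda^{1/2}+\alpha^{1/3}\Lambda^{2/3}\big).
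\]
\end{lemma}

\begin{proof}
Let $\Delta=\min_{1\le k\le N-1}(E_k+E_{N-k})-E_N>0$.

\textbf{Step 1} (a localized state).
For large $R$ there is a normalized $\Psi\in\mathcal Q$ with
\[
\langle H_N\rangle_\Psi\le E_N+CR^{-2},\qquad
\Big|\frac1N\sum_ix_i\Big|\le R\ \text{ on its support}.
\]
To find it, localize the center of mass of an approximate minimizer on the scale
$R$ by the IMS formula, and use translation invariance. Since $E_N\le0$, the
bound \eqref{apriori} holds for large $R$. Let $\mathfrak p$ be the probability
in $\Psi$ that $\max_i|x_i|>3R$.

We sum Lemma~\ref{lem.cut} over $\omega$, integrate over $|t|\le4R$, and average
over $\nu\in\mathbb S^2$. We denote the last two operations by $\int d\mu$. The
IMS formula reads
\[
\sum_\omega\langle H_N\rangle_{\Psi_\omega}=\langle H_N\rangle_\Psi
+\frac{\pi^2}{16s^2}\sum_i\big\langle\1(|\nu\cdot x_i-t|<s)\big\rangle_\Psi .
\]
Hence
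\begin{equation}\label{averaged}
\begin{split}
&\Delta\int\sum_{\omega\text{ nonconstant}}\|\Psi_\omega\|^2\,d\mu
+(U-2\alpha)\int\sum_\omega\langle W_\omega\rangle_{\Psi_\omega}\,d\mu\\
&\quad\le\frac CR+\frac{CN}s
+\int\sum_{\omega,i}\Big\langle\phi(\1_{-\omega_i}g_i)
+\|\1_{-\omega_i}\nabla F_i\|_2^2\Big\rangle_{\Psi_\omega}d\mu .
\end{split}
\end{equation}

\textbf{Step 2} (the left side).
Suppose $|x_i|>3R$. The directions with $\nu\cdot x_i\ge\frac23|x_i|$ have
normalized measure $1/6$. For such $\nu$, some $j$ has $\nu\cdot x_j\le R$, and
for $R+s<t<2R-s$ we have $\chi_+(x_i)=\chi_-(x_j)=1$. So the first integral in
\eqref{averaged} is at least $\frac16(R-2s)\mathfrak p$.

Suppose instead that all $|x_i|\le3R$, and let $R\ge s$. For each pair,
\[
\chi_+(x_i)^2\chi_-(x_j)^2+\chi_-(x_i)^2\chi_+(x_j)^2
\ge\big|\chi_+(x_i)^2-\chi_+(x_j)^2\big| .
\]
The integral of the right side over $|t|\le4R$ is $|\nu\cdot(x_i-x_j)|$, whose
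average over $\nu$ is $\frac12|x_i-x_j|$. So the second integral in
\eqref{averaged} is at least $\frac14N(N-1)(1-\mathfrak p)$.

Consequently, for large $R$ the left side of \eqref{averaged} is at least
$\frac14(U-2\alpha)N(N-1)$, whatever the value of $\mathfrak p$.

\textbf{Step 3} (the right side).
Put $d=\nu\cdot x_i-t$. If $\chi_+(x_i)\ne0$, then $d>-s$, and \eqref{Fprop}
gives
\[
\|\1_-\nabla F_i\|_2^2\le C\alpha\max\{s,|d|\}^{-3}.
\]
The same holds with the signs exchanged. These terms therefore contribute at
most $C\alpha N/s^2$. The field terms add up to
$\sum_i\langle\phi(h_i)\rangle_\Psi$, where
\[
h_i(y)=g_i(y)\int\big(\chi_+(x_i)^2\1_-(y)+\chi_-(x_i)^2\1_+(y)\big)\,d\mu .
\]
On the support of $g_i$ the integrand vanishes for $|d|>s$. Hence
$0\le h_i\le2sG_i$, and by \eqref{dom} and \eqref{apriori} the field terms
contribute at most $Cs\Lambda N$.

\textbf{Conclusion.}
Letting $R\to\infty$, we arrive at
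\[
(U-2\alpha)(N-1)\le C\Big(\frac1s+\frac\alpha{s^2}+s\Lambda\Big)
\qquad\text{for all }s>0 .
\]
We choose $s=\Lambda^{-1/2}+(\alpha/\Lambda)^{1/3}$ and use
$U-2\alpha\ge2\alpha\epsilon$ and $N\ge2$.
\end{proof}

\section{Hardy estimates for one polaron}
We first apply the dressing transformation of Lee, Low, Pines and Gross
(see~\cite{LLP,GW}). Let
\[
f=(1-\Delta)^{-1}G=G\star\frac{e^{-|y|}}{4\pi|y|},\qquad J=\nabla f,\qquad
g=G-f=-\Delta f .
\]
From here on $g$ has this new meaning. By the Fourier transform,
\[
\|J\|_2^2=\frac\alpha2,\qquad
2\langle f,G\rangle_2-\|f\|_2^2=\frac{3\alpha}2,\qquad
(g\star g)(x)=\alpha e^{-|x|}\Big(\frac1{|x|}-\frac12\Big).
\]
Splitting $G$ smoothly into a part supported in $|y|\le1/2$ and a smooth
remainder, we see that
\begin{equation}\label{Jdecay}
|J(y)|\le C\sqrt\alpha\,|y|^{-3}\ \text{ for }|y|\ge1,\qquad
\int(1+|y|^2)|J|^2\le C\alpha .
\end{equation}
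For a real vector field $h$ we define the form
\[
\V_i(h)[\psi]=\int\Big(-4\,\mathrm{Im}(a(h)\psi,p_i\psi)+2|a(h)\psi|^2
-2\,\mathrm{Re}(a^*(h)\psi,a(h)\psi)\Big)dX ,
\]
with summation over the three components.

The unitary $D(\sum_if_i)$ preserves $\mathcal Q$. By \eqref{weyl} it turns
$p_i$ into $p_i+i(b^*-b)$ with $b=a(J_i)$, and it turns the coupling
$-\phi(G_i)$ into $-\phi(g_i)$. Since $\dv_{x_i}J_i=g_i$, normal ordering gives
\[
\big(p_i+i(b^*-b)\big)^2-\phi(g_i)=p_i^2+\V_i(J_i)+\frac\alpha2 .
\]
The scalar terms are $-3\alpha/2$ for each particle and $2g\star g-2G\star G$
for each pair. Thus $H_N$ is unitarily equivalent to
\begin{equation}\label{dressed}
\widetilde H_N=\sum_i\big(p_i^2+\V_i(J_i)-\alpha\big)+\N+\sum_{i<j}v(x_i-x_j),
\end{equation}
where
\begin{equation}\label{vbound}
v(x)=\frac{U-2\alpha}{|x|}+2(g\star g)(x)\ge-\alpha e^{-|x|}
\qquad\text{if }U\ge2\alpha .
\end{equation}
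We put $\K=\widetilde H_1-E_1\ge0$.

\begin{lemma}[Polaron Hardy inequality]\label{lem.hardy}
There is $\alpha_0\in(0,1]$ such that the following holds for
$\alpha\le\alpha_0$. Let $z_1,\dots,z_n\in\R^3$, $n\le1/\alpha$, and
$w(x)=(1+\min_j|x-z_j|)^{-2}$. Then
\begin{equation}\label{hardy1}
\sum_{j=1}^n(1+|x-z_j|)^{-2}\le Cn\K,
\end{equation}
\begin{equation}\label{hardy2}
p\cdot w\,p+w\N\le C\K .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cs}, for small $\alpha$ we have
$\pm\V_1(J_1)\le\frac12(p^2+\N)+C\alpha^2$. Trial states without phonons show
that $E_1\le-\alpha$. Hence the form $\K$ is closed on $\mathcal Q$, and
\begin{equation}\label{coercive}
\K\ge\frac12(p^2+\N)-C\alpha^2 .
\end{equation}

\textbf{Step 1} (the dispersion relation).
Let $P_f$ be the phonon momentum. The total momentum $P=p+P_f$ commutes with
$\K$, $p$ and $\N$. The fiber of $\widetilde H_1$ at total momentum $\xi$ is a
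form on $\F$ which is a polynomial in $(\xi,\sqrt\alpha)$. Its coefficients are
form bounded relative to $P_f^2+\N+1$. At $(\xi,\sqrt\alpha)=(0,0)$ it equals
$P_f^2+\N$, whose lowest eigenvalue is simple and isolated.

By analytic perturbation theory~\cite[Chapter VII]{Kato}, the ground state
energy $E(\xi)$ of the fiber is real analytic in $(\xi,\sqrt\alpha)$ near
$(0,0)$. It is even in $\xi$ by reflection symmetry, and it equals $\xi^2$ at
$\alpha=0$. So there is $\xi_0\in(0,1]$ such that, for small $\alpha$,
\[
E(\xi)\ge E(0)+\xi^2/2\ge E_1+\xi^2/2\qquad\text{for }|\xi|\le\xi_0 .
\]
For $|\xi|>\xi_0$ we use \eqref{coercive} and
$(\xi-P_f)^2+\N\ge\min\{\xi^2,1\}$, and get $E(\xi)\ge E_1+\xi_0^2/4$ for small
$\alpha$. Therefore
\begin{equation}\label{dispersion}
\K\ge c\,\varphi(P),\qquad\varphi(\xi)\coloneqq\frac{\xi^2}{1+\xi^2}.
\end{equation}

\textbf{Step 2} (proof of \eqref{hardy1}).
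Let $u=(1+|x-z|)^{-1}$. Hardy's inequality gives $u(1+p^{-2})u\le5$, which is
equivalent to $u^2\le5\varphi(p)$. Conjugation by $e^{ix\cdot P_f}$ fixes $x$ and
takes $p$ to $P$. Thus $u^2\le5\varphi(P)$. This proves \eqref{hardy1}, and also
$w\le5n\varphi(P)$.

\textbf{Step 3} (proof of \eqref{hardy2}).
Let $\Theta=\1(\K\le\alpha^2)$, and let $A$ be $\N^{1/2}$ or a component of $p$.
By \eqref{coercive},
\[
\|A(1-\Theta)\psi\|^2\le C\langle\K\rangle_\psi,\qquad\|A\Theta\|\le C\alpha .
\]
Since $A\Theta$ commutes with $P$, it follows from \eqref{dispersion} that
\[
\|w^{1/2}A\Theta\psi\|^2\le5n\|A\Theta\,\varphi(P)^{1/2}\psi\|^2
\le Cn\alpha^2\langle\K\rangle_\psi .
\]
As $w\le1$ and $n\alpha^2\le1$, the two estimates give \eqref{hardy2}.
\end{proof}

\section{Splitting into single polarons}
The aim of this section is the following lemma.

\begin{lemma}\label{lem.lower}
There is a universal constant $c_0>0$ such that $E_N\ge NE_1$ whenever
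$U\ge2\alpha$ and $\alpha N\le c_0$.
\end{lemma}

\begin{proof}
Let $N\ge2$, $c_0\le\alpha_0$, and let $\psi\in\mathcal Q$ be normalized. We
bound $\langle\widetilde H_N\rangle_\psi$ from below.

\textbf{Step 1} (sharing the phonons).
We define
\[
\vartheta_i(y)=\frac\pi2\min\Big\{1,\frac{2|y-x_i|+10}{\delta_i}\Big\},\qquad
m_i=\cos\vartheta_i,\qquad\lambda=1-\sum_im_i^2 .
\]
The function $m_i$ vanishes outside the ball
$B_i=\{2|y-x_i|+10<\delta_i\}$, which is empty if $\delta_i\le10$. These balls
are disjoint, and $\lambda=1$ outside their union. On $B_i$ we have
\begin{equation}\label{lambda}
\lambda=\sin^2\vartheta_i\ge\Big(\frac{2|y-x_i|+10}{\delta_i}\Big)^2,\qquad
|\nabla_{x_i}\vartheta_i|^2\le\frac{9\pi^2}{4\delta_i^2}\le\frac\lambda4 .
\end{equation}
We introduce the functions of $X$
\[
\mathfrak n_i=(\psi,d\Gamma(m_i^2)\psi),\qquad
\mathfrak g=(\psi,d\Gamma(\lambda)\psi),\qquad w_i=(1+\delta_i)^{-2}.
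\]
Then $(\psi,\N\psi)=\mathfrak g+\sum_i\mathfrak n_i$.

Let $\mathcal J_i\colon\F\to\F\otimes\F$ be the second quantization of the
isometry $h\mapsto(h\cos\vartheta_i,h\sin\vartheta_i)$, and put
$\psi_i=\mathcal J_i\psi$. In the $n$-phonon sector, $\mathcal J_i$ multiplies by
the unit vector $\bigotimes_{k=1}^n(\cos\vartheta_i(y_k),\sin\vartheta_i(y_k))$.
The $x_i$-gradient of this vector is orthogonal to it and has squared norm
$\sum_k|\nabla_{x_i}\vartheta_i(y_k)|^2$. So, pointwise in $X$,
\begin{equation}\label{ims}
\mathcal J_i^*p_i\psi_i=p_i\psi,\qquad
|p_i\psi_i|^2=|p_i\psi|^2+(\psi,d\Gamma(|\nabla_{x_i}\vartheta_i|^2)\psi).
\end{equation}
Moreover $(a(h)\otimes1)\mathcal J_i=\mathcal J_ia(m_ih)$ and
$(\psi_i,(\N\otimes1)\psi_i)=\mathfrak n_i$.

Let $\K$ act on $x_i$ and on the first factor of $\F\otimes\F$, and write
$\kappa_i=\langle\K\rangle_{\psi_i}\ge0$. The identities above give
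\[
\kappa_i+E_1=\|p_i\psi\|^2+\V_i(m_iJ_i)[\psi]-\alpha+\int\mathfrak n_i\,dX
+\langle d\Gamma(|\nabla_{x_i}\vartheta_i|^2)\rangle_\psi .
\]
Comparing with \eqref{dressed}, and using \eqref{vbound} and \eqref{lambda}, we
find
\begin{equation}\label{split}
\begin{split}
\langle\widetilde H_N\rangle_\psi-NE_1
&\ge\sum_i\kappa_i+\frac34\int\mathfrak g\,dX
-\alpha\sum_{i<j}\langle e^{-|x_i-x_j|}\rangle_\psi\\
&\quad+\sum_i\big(\V_i(J_i)-\V_i(m_iJ_i)\big)[\psi].
\end{split}
\end{equation}

We apply Lemma~\ref{lem.hardy} to $\psi_i$, with the other particles as the
points $z_j$. Since $|\psi_i|=|\psi|$, and in view of \eqref{ims}, we obtain
\begin{equation}\label{usehardy}
\begin{split}
\sum_{j\ne i}\big\langle(1+|x_i-x_j|)^{-2}\big\rangle_\psi&\le CN\kappa_i,\\
\int w_i\big(|p_i\psi|^2+\mathfrak n_i\big)\,dX&\le C\kappa_i .
\end{split}
\end{equation}

\textbf{Step 2} (the omitted coupling).
We claim that
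\begin{equation}\label{omitted}
\int\frac{(1-m_i)^2|J_i|^2}{\lambda}\,dy\le C\alpha w_i .
\end{equation}
On $B_i$ we have $(1-m_i)^2/\lambda\le1-m_i\le\vartheta_i^2/2$. Outside all the
balls we have $(1-m_i)^2/\lambda=1\le\vartheta_i^2$. Since
$\vartheta_i^2\le Cw_i(1+|y-x_i|^2)$, these two regions contribute at most
$C\alpha w_i$ by \eqref{Jdecay}.

Now let $j\ne i$ and $B_j\ne\emptyset$, so that
$10<\delta_j\le|x_i-x_j|$. By \eqref{lambda} we have
$\int_{B_j}\lambda^{-1}\le C\delta_j^3$. On the ball
$B_j'=\{|y-x_j|<\delta_j/2\}\supset B_j$, the distance $|y-x_i|$ lies between
$\frac12|x_i-x_j|$ and $\frac32|x_i-x_j|$. Hence
\[
\int_{B_j}\frac{|J_i|^2}{\lambda}\le\frac{C\alpha\,\delta_j^3}{|x_i-x_j|^6}
\le C\alpha\int_{B_j'}\frac{dy}{|y-x_i|^6}.
\]
The balls $B_j'$ are disjoint, and their distance from $x_i$ is at least
$\frac12\max\{\delta_i,10\}$. The sum over $j$ is thus at most
$C\alpha(1+\delta_i)^{-3}$. This proves \eqref{omitted}.

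Put $b'=a(m_iJ_i)$ and $b''=a((1-m_i)J_i)$. From \eqref{cs} and \eqref{omitted},
pointwise in $X$,
\[
|b'\psi|^2\le\alpha\,\mathfrak n_i,\qquad|b''\psi|^2\le C\alpha w_i\,\mathfrak g .
\]
Every term of $\V_i(J_i)-\V_i(m_iJ_i)$ contains a factor $b''$, and the
annihilation operators commute. By \eqref{cs}, the modulus of the integrand is
therefore at most
\begin{align*}
&C|b''\psi|\big(|p_i\psi|+|b'\psi|+|b''\psi|+\sqrt\alpha\,|\psi|\big)\\
&\qquad\le\Big(\frac1{4N}+C\alpha\Big)\mathfrak g
+C\alpha Nw_i\big(|p_i\psi|^2+\mathfrak n_i+\alpha|\psi|^2\big).
\end{align*}

\textbf{Conclusion.}
We insert this in \eqref{split}, and use \eqref{usehardy},
$e^{-r}\le C(1+r)^{-2}$ and $\alpha N\le1$. The result is
\[
\langle\widetilde H_N\rangle_\psi-NE_1
\ge(1-C\alpha N)\sum_i\kappa_i+\Big(\frac12-C\alpha N\Big)\int\mathfrak g\,dX .
\]
The right side is nonnegative if $c_0$ is small enough.
\end{proof}

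\section*{Proof of Theorems \ref{thm.size} and \ref{thm.weak}}
Subadditivity gives $E_N\le NE_1$. So Lemma~\ref{lem.lower} proves
Theorem~\ref{thm.weak} (i).

Let $U>2\alpha$, and suppose that $N$ polarons bind. Inserting the value of
$\Lambda$ in Lemma~\ref{lem.upper}, we get
\[
N\le C\Big(\alpha^{-1/2}\epsilon^{-3/2}+\gamma^{1/2}\epsilon^{-3/2}
+(1+\gamma\alpha)^{2/3}\epsilon^{-5/3}\Big).
\]
For $\gamma=1$ this is the bound for electrons in Theorem~\ref{thm.size}. In
both cases $\gamma\le\epsilon^{-4/3}$, and so
\begin{equation}\label{final}
N\le C\big(\alpha^{-1/2}\epsilon^{-3/2}+(1+\alpha)^{2/3}\epsilon^{-3}\big).
\end{equation}
Binding implies $E_N<NE_1$, so $\alpha N>c_0$ by Lemma~\ref{lem.lower}. If
$\alpha\le c\epsilon^3$ with $c\le1$, then \eqref{final} gives
$\alpha N\le C\sqrt c$, which is a contradiction for small $c$. Hence binding is
possible only if $\alpha>c\epsilon^3$. In that case \eqref{final} gives
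$N\le C(1+\alpha)^{2/3}\epsilon^{-3}$, and Theorem~\ref{thm.size} is proved.

If $\alpha\le c\epsilon^3$, we have just seen that no $N\ge2$ binds. Then each
$E_N$ equals $E_k+E_{N-k}$ for some $1\le k\le N-1$, and induction gives
$E_N=NE_1$. This proves Theorem~\ref{thm.weak} (ii).\qed

\section*{Proof of Corollary \ref{cor}}
By induction on $M$, every $E_M$ can be written as $\sum_jE_{n_j}$ with
$\sum_jn_j=M$ and $1\le n_j\le N_c$. Let $n_*$ minimize $E_n/n$ over
$1\le n\le N_c$. For $N\ge N_c^2$, such a decomposition of $M=N+n_*$ has at least
$n_*$ parts. By the pigeonhole principle, a nonempty subfamily of the parts has
sum $mn_*$ for some integer $m\ge1$. The energy of this subfamily is at least
$mE_{n_*}$. Subadditivity, applied to $m-1$ copies of $n_*$ and the remaining
parts, gives $E_{N+n_*}\ge E_{n_*}+E_N$. The reverse inequality is subadditivity
itself.\qed

\end{document}
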